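\documentclass[a4paper,11pt,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\numberwithin{equation}{section}
\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Prop}[The]{Proposition}
\theoremstyle{remark}
\newtheorem{Rk}[The]{Remark}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\capa}{cap}

\title{\normalsize\textbf{GAUSSIAN FLUCTUATIONS FOR FIRST PASSAGE PERCOLATION\\ ON THREE-DIMENSIONAL RANDOM INTERLACEMENTS}}
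\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-1.5cm}

\begin{abstract}
Give weight one to the vertices of $\Z^3$ covered by random interlacements at level $u$, and weight zero to the others. For every $u>u_*$, we show that the variance of the resulting first passage percolation (FPP) distance at scale $N$ lies between $cN$ and $CN\log N$, so that the fluctuation exponent equals $1/2$. For almost every direction, we prove that the passage time to the plane at distance $N$ has variance of exact order $N\log N$, and satisfies a central limit theorem with linear centering. No assumption is made on the limit shape. The main step is to show that passage times barely change when the environment is translated by the largest distance over which geodesics can wander.
\end{abstract}

\section{Introduction}

Once passage times are known to grow linearly, the main questions of first passage percolation are the size of their fluctuations and their limit law, see \cite{ADH}. For independent weights on $\Z^d$, the classical bounds on the variance at distance $N$ are $CN$ \cite{Kes} and $CN/\log N$ \cite{BKS}. Stronger bounds have recently been obtained for rotationally invariant models \cite{BSS,ABR}, but to our knowledge the order of the variance remains unknown in all these cases. In this article we answer both questions for a strongly correlated model on $\Z^3$.

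Let $\I^u\subset\Z^3$ be the interlacement set at level $u$ of Sznitman \cite{Szn}, that is the trace of a Poisson cloud of doubly infinite random walks. Let $\V^u$ be its complement, and $u_*$ the critical parameter for the percolation of $\V^u$. For a nearest neighbor path $\gamma$, a vertex $x$ and a set or vertex $A$, put
\[
T(\gamma)=|\gamma\cap\I^u|,\qquad T(x,A)=\min\{T(\gamma):\ \gamma\text{ goes from }x\text{ to }A\}.
\]
Points of $\R^3$ are rounded to a nearest vertex when needed. Andres and Prévost \cite{AP} initiated the study of this distance. Together with the sharpness of the phase transition \cite{DGRST}, their work shows that $\mu(x)=\lim_n\E[T(0,nx)]/n$ is a norm for all $u>u_*$. Prévost \cite[Theorem~1.3]{Pre} then identified the cost for the passage time to the complement of the ball of radius $N$ to be a small multiple of $N$: on the exponential scale it is $\frac\pi3(\sqrt u-\sqrt{u_*})^2N/\log N$. These results describe the first order and the far lower tail of $T$. We study its typical fluctuations, and fix $u>u_*$ from now on.

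\subsection{The fluctuation exponent}

\begin{The}\label{the:exponent}
There exist $0<c,C<\infty$, depending only on $u$, such that for every non-empty $A\subset\Z^3$ at Euclidean distance $N\geq C$ from the origin,
\[
cN\leq\Var T(0,A)\leq CN\log N.
\]
\end{The}

This covers the distance between two points in any direction, as well as the distance $d_u(N)$ of \cite{Pre}. The fluctuation exponent is thus $1/2$, and the sublinear variance bound of \cite{BKS} fails for interlacements on $\Z^3$.

\subsection{The central limit theorem}

For a unit vector $\theta\in\R^3$ and a real number $N\geq1$, let
\[
H(N)=T\big(0,\{x\in\Z^3:x\cdot\theta\geq N\}\big),\qquad\lambda=\min\{\mu(x):x\cdot\theta=1\},\qquad\psi(x)=\mu(x)-\lambda\,x\cdot\theta .
\]
We call $\theta$ \emph{curved} if there exist $c>0$ and $v\in\R^3$ with $v\cdot\theta=1$ and $\psi(v)=0$ such that
\begin{equation}\label{eq:curved}
\psi(x)\geq c\,\dist(x,\R_+v)^2/|x|\quad\text{for all }x\in\R^3\setminus\{0\}.
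\end{equation}
Whatever the norm $\mu$ is, almost every $\theta$ is curved, see Lemma~\ref{lem:curved}.

\begin{The}\label{the:clt}
For every curved $\theta$, hence for Lebesgue-almost every $\theta$, there exist $0<c,C<\infty$ such that the following holds.
\begin{enumerate}
\item[(i)] For $N\geq C$, the variances of $H(N)$ and of $T(0,Nv)$ belong to $[cN\log N,CN\log N]$.
\item[(ii)] For $N\geq C$, one has $|\E[H(N)]-\lambda N|\leq C\sqrt N(\log N)^{2/5}$.
\item[(iii)] As $N\to\infty$,
\[
\frac{H(N)-\lambda N}{\sqrt{\Var H(N)}}\ \text{ converges in law to a standard Gaussian variable.}
\]
\end{enumerate}
\end{The}

Gaussian limits are known for paths confined to thin cylinders \cite{CD}, and for critical planar FPP, where the time constant vanishes \cite{KZ}. In Theorem~\ref{the:clt} the paths are unrestricted and the time constant is positive. For correlated environments, the closest results we know of are the upper bounds of Dewan \cite{Dew} on the variance for Gaussian fields, and the bounds of Lacoin \cite{Lac} on the wandering exponent in long-range Poissonian potentials. We are not aware of earlier results on the order of the variance, or on a limit law, for FPP on interlacements.

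\begin{Rk}
We do not prove that all directions are curved, nor that $\Var H(N)/(N\log N)$ converges, and the limit law is only obtained for passage times to planes. The exponent $2/5$ is not optimized: what matters is that it is smaller than $1/2$.
\end{Rk}

\subsection{Sketch of the proofs}

A path which goes straight to distance $N$ meets about $N/\log N$ trajectories, each about $\log N$ times. This suggests a variance $N\log N$. The upper bound follows from Poisson functional inequalities, once geodesics are known to be one-dimensional at all scales. For the lower bound, a local modification shows that geodesics contain order $N$ vertices visited by a single trajectory. The passage time is then correlated with the number of trajectories hitting a thin tube, whose capacity $N/\log N$ is also behind the result of \cite{Pre}.

For the limit law we show that $H(kN)$ is close to a sum of $k$ almost independent copies of $H(N)$. The difficulty is that a geodesic chooses where to cross each intermediate plane, in a window of some unknown width $W\geq\sqrt N$. We need this choice to gain only $o(\sqrt{N\log N})$. This reduces to Proposition~\ref{pro:translation}, which says that translating the environment by about $W$ has a negligible effect.

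Its proof has three parts. First, a spectral inequality (Lemma~\ref{lem:spectral}) reduces the translation of the whole cloud to that of one added trajectory. Second, after resampling a small fraction of the cloud in two independent ways, the two geodesics are at distance $W^{1-o(1)}$ from each other most of the time. Here we use the averaging idea of \cite{BKS}, and the link between hypercontractivity and chaos from \cite{Cha}. Hypercontractivity fails for general Poisson functionals, and we recover it by smoothing the minimum over paths. Third, the effects of one trajectory on two distant pieces of geodesics are coupled, to leading order, only through the Green function (Lemma~\ref{lem:far}), which is hardly affected by the translation.

\subsection{Outline of the rest of the article}

Section~\ref{sec:prelim} collects the inputs on interlacements and proves two lemmas on Poisson functionals. Section~\ref{sec:reg} deals with the regularity of geodesics and with concentration. Theorems~\ref{the:exponent} and \ref{the:clt}(i) are proved in Section~\ref{sec:lower}. Section~\ref{sec:clt} deduces the rest of Theorem~\ref{the:clt} from Proposition~\ref{pro:translation}, which is proved in Section~\ref{sec:translation}.

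The letters $c,C$ stand for positive constants whose value may vary, while numbered constants keep their value. They may depend on $u$, and on $\theta$ once a curved direction has been fixed. The scale $N$ is always assumed large enough.

\section{Preliminaries}\label{sec:prelim}

We write $B(x,r)$ for the Euclidean ball in $\Z^3$, $B(r)=B(0,r)$, and $[x]$ for a vertex nearest to $x\in\R^3$. Paths are finite, self-avoiding, and identified with their set of vertices. A \emph{geodesic} from $x$ to $A$ is a path realizing $T(x,A)$ which meets $A$ only at its last vertex. Subpaths of geodesics are geodesics. The function $T$ satisfies the triangle inequality and $T(x,y)\leq1+\sqrt3|x-y|$. If $y_0,\dots,y_k$ appear in this order on a path $\gamma$, then $\sum_iT(y_{i-1},y_i)\leq T(\gamma)+k$.

\subsection{Random interlacements}

The Green function of simple random walk is positive definite and satisfies
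\begin{equation}\label{eq:green}
g(x,y)=\frac{3}{2\pi|x-y|}+O(|x-y|^{-3}),
\end{equation}
and a walk from $x$ hits $B(y,r)$, $r\geq1$, with probability at most $Cr/|x-y|$, see \cite{LL}. We put $g(A,A')=\sum_{x\in A,y\in A'}g(x,y)$.

Let $\nu$ be $u$ times the interlacement measure of \cite{Szn} on doubly infinite trajectories modulo time shift. Then $\I^u$ is the trace of a Poisson process $\omega$ with intensity $\nu$. The trajectories hitting a finite set $K$ have mass $u\capa(K)$, and are simple random walks from their first visit to $K$ on. The measure $\nu$ is translation invariant, and for measurable $f\geq0$,
\begin{equation}\label{eq:rooted}
\int\sum_{k\in\Z}f(w_{k+\cdot})\,\nu(dw)=u\sum_{x\in\Z^3}E_x[f],
\end{equation}
where under $E_x$ the past and the future are independent simple random walks from $x$. Indeed, the contribution of first visits to $x$ is given by the definition of $\nu$ on trajectories hitting $\{x\}$, and that of later visits follows by reversing loops.

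Let $X_\gamma(w)$ be the time spent by $w$ in a finite set $\gamma$, and $\langle\cdot,\cdot\rangle$ the scalar product of $L^2(\nu)$. Ordering the visit times, we get from \eqref{eq:rooted} and the Markov property that
\begin{equation}\label{eq:moments12}
\int X_\gamma\,d\nu=u|\gamma|,\qquad\langle X_\gamma,X_{\gamma'}\rangle\leq2u\,g(\gamma,\gamma'),
\end{equation}
and, for finite sets $\gamma_1,\dots,\gamma_m$ and integers $p\geq2$,
\begin{equation}\label{eq:momentsp}
\int\Big(\sum_iX_{\gamma_i}\Big)^pd\nu\leq u\,p!\sum_{i,j}g(\gamma_i,\gamma_j)\,\Big(\sup_x\sum_ig(x,\gamma_i)\Big)^{p-2}.
\end{equation}

We write $\P^a$ when the level $u$ is replaced by $a$. By sharpness of the phase transition \cite{DGRST}, for each $a>u_*$ there are $c,C$ such that
\begin{equation}\label{eq:sharp}
\P^a\big(0\text{ is connected to }B(r)^c\text{ in }\V^a\big)\leq C\exp(-r^c)\quad\text{for all }r\geq1.
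\end{equation}
The local time at a vertex is a sum of i.i.d.\ exponential variables, one for each visit. We use the following decoupling inequality. Let $\eps\in(0,1/2)$, $r\geq1$, and let $x_1,\dots,x_m$ be at mutual distance at least $C\eps^{-C}r$. If each $A_i$ is a decreasing event of the local times in $B(x_i,r)$, then
\begin{equation}\label{eq:decoupling}
\P^{a(1+\eps)}\Big(\bigcap_{i\leq m}A_i\Big)\leq\prod_{i\leq m}\P^a(A_i)+Cm\exp(-ca\eps^2r).
\end{equation}
The same holds for increasing events with $1-\eps$ in place of $1+\eps$. This is \cite[Proposition~3.3]{Pre}, combined with \cite[Proposition~3.2]{Pre} applied to each ball separately. It rests on the soft local times of \cite{PT}.

\subsection{Poisson functionals}

For a function $F$ of $\omega$, let $D_wF=F(\omega+\delta_w)-F(\omega)$. We write $\|\cdot\|$ for the norms of $L^2(\P)$ and $L^2(\P\otimes\nu)$. Let $\omega_t$ be obtained by keeping each point of $\omega$ with probability $e^{-t}$ and adding an independent Poisson process of intensity $(1-e^{-t})\nu$, and let $P_tF=\E[F(\omega_t)\,|\,\omega]$. The following facts can be found in \cite{Las,LP}. A square integrable $F$ has a chaos expansion with symmetric kernels $f_k\in L^2(\nu^{\otimes k})$, for which $\|F\|^2=\sum_kk!\|f_k\|^2$ and $\|DF\|^2=\sum_kk\,k!\|f_k\|^2$, and $P_t$ multiplies $f_k$ by $e^{-kt}$. When $\|DF\|$ and $\|DF'\|$ are finite,
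\begin{equation}\label{eq:OU}
\begin{gathered}
DP_tF=e^{-t}P_tDF,\qquad\|F-P_tF\|^2\leq t\|DF\|^2,\\
\Cov(F,F')=\int_0^\infty e^{-t}\,\E\langle DF(\omega),DF'(\omega_t)\rangle\,dt .
\end{gathered}
\end{equation}
We also use the Mecke formula and the Harris--FKG inequality. Finally, with $\Ent(F)=\E[F\log F]-\E[F]\log\E[F]$, Wu's inequality \cite{Wu} states that for integrable $F>0$,
\begin{equation}\label{eq:Wu}
\Ent(F)\leq\E\int\Psi\big(F(\omega),F(\omega+\delta_w)\big)\nu(dw),\qquad\Psi(a,b)=b\log\frac ba-b+a\leq\frac{(b-a)^2}{a}.
\end{equation}

For $z\in\Z^3$, let $F^z(\omega)=F(\omega-z)$, and let $U_z$ be the unitary operator $U_zf(w)=f(w-z)$ on $L^2(\nu)$. In the expression $U_zDF$, only the added trajectory is translated.

\begin{Lem}\label{lem:spectral}
If $\|F\|,\|DF\|<\infty$, then $\|F^z-F\|^2\leq2\,\|DF\|\,\|(1-U_z)DF\|$.
\end{Lem}
\begin{proof}
The $k$-th kernel of $F^z$ is $V_1\cdots V_kf_k$, where $V_i$ is $U_z$ acting on the $i$-th variable. Complex numbers of modulus one satisfy $|1-\prod_ia_i|^2\leq2|1-\prod_ia_i|\leq2\sum_i|1-a_i|$. By the spectral theorem for the commuting unitaries $V_i$, and the symmetry of $f_k$,
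\[
\|(1-V_1\cdots V_k)f_k\|^2\leq2k\,\big\langle f_k,|1-V_1|f_k\big\rangle\leq2k\,\|f_k\|\,\|(1-V_1)f_k\|.
\]
Multiply by $k!$, sum over $k$, and use the Cauchy--Schwarz inequality together with $\|(1-U_z)DF\|^2=\sum_kk\,k!\|(1-V_1)f_k\|^2$.
\end{proof}

Restricted forms of hypercontractivity were deduced from \eqref{eq:Wu} in \cite{NPY}. We need the following variant.

\begin{Lem}\label{lem:hyper}
Let $\eta\in(0,1/2]$ and let $f$ be a functional with values in $[0,1]$. Assume that the set $\mathcal E=\{(\omega,w):f(\omega+\delta_w)>2f(\omega)\}$ has $\P\otimes\nu$-measure at most $\eta^4$. Then
\[
\E[(P_tf)^2]\leq C(\E[f]+\eta)^{1+t/6}\quad\text{for all }t\in[0,1].
\]
\end{Lem}
\begin{proof}
Let $F_t=P_tf+\eta\in[\eta,2]$. By definition of $\omega_t$,
\[
P_tf(\omega+\delta_w)\leq2P_tf(\omega)+\P\big((\omega_t,w)\in\mathcal E\,\big|\,\omega\big).
\]
By Markov's inequality, $F_t(\omega+\delta_w)\leq2F_t(\omega)$ outside a set of measure at most $\eta^3$. We apply \eqref{eq:Wu} to $F_t^2$. The integrand is at most $9(D_wF_t)^2$ outside this set, and at most $C/\eta$ on it. Hence $\Ent(F_t^2)\leq9\|DF_t\|^2+C\eta^2$.

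Let $a=\E[f]+\eta=\E[F_t]$ and $\ell(t)=\log(\|F_t\|^2/a^2)\geq0$. Jensen's inequality gives $\Ent(F_t^2)\geq\|F_t\|^2\ell(t)$. Moreover $\|F_t\|\geq\eta$ and $\frac d{dt}\|F_t\|^2=-2\|DF_t\|^2$ for $t>0$. Therefore $\ell'\leq-\frac29(\ell-C)$, and $\ell(t)\leq C+e^{-2t/9}\ell(0)$. We conclude using $\ell(0)\leq\log(2/a)$ and $e^{-2t/9}\leq1-t/6$.
\end{proof}

\section{Regularity of geodesics and concentration}\label{sec:reg}

We say that an event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(N^{-k})$ for every $k$. Throughout the article,
\[
Q=\exp\big((\log N)^{1/40}\big),
\]
which is larger than any power of $\log N$ and smaller than any positive power of $N$.

\subsection{Rare events along paths}

\begin{Lem}\label{lem:sparse}
Let $a\neq a'$ be positive and let $r$ be an integer which is large enough in terms of $a,a'$. Let $A$ be an event of the local times in $B(r)$, decreasing if $a'<a$ and increasing if $a'>a$, with $\P^{a'}(A)\leq r^{-30}$. Call $x$ marked if the translate of $A$ by $x$ occurs. Then for all $n\geq r^{10}$,
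\[
\P^a\left(\begin{array}{c}\text{some path from $0$ with $n$ vertices has}\\ \text{more than $3r^{-1/4}n$ marked vertices}\end{array}\right)\leq Cn^3\exp(-n^{1/100}).
\]
\end{Lem}
\begin{proof}
Let $r_0=r$, $r_{k+1}=r_k^5$, $\delta_0=0$ and $\delta_{k+1}=\delta_k+r_k^{-1/4}$. Call $x$ $k$-bad if some path from $x$ with $r_k$ vertices has more than $\delta_kr_k$ marked vertices. This is an event of the local times in $B(x,2r_k)$, with the same monotonicity as $A$. Let $a_0=a'$ and $a_{k+1}=a_k(1\pm\eps_k)$ with $\eps_k=c(k+1)^{-2}$, the sign and $c$ being such that $a_k$ moves towards $a$ without reaching it. Let $p_k=\P^{a_k}(0\text{ is $k$-bad})$. A union bound gives $p_0\leq r_0^{-20}$.

If $0$ is $(k+1)$-bad, cut the corresponding path into $r_k^4$ pieces with $r_k$ vertices. At least $r_k^{15/4}$ of these pieces start at a $k$-bad vertex. As these vertices are distinct, we can select $m=\lceil\sqrt{r_k}\rceil$ of them at mutual distance at least $2C\eps_k^{-C}r_k$. If $p_k\leq r_k^{-20}$, then by \eqref{eq:decoupling}
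\[
p_{k+1}\leq(Cr_k^{15})^m\big(p_k^m+Cm\,e^{-c\eps_k^2r_k}\big)\leq e^{-\sqrt{r_k}}\leq r_{k+1}^{-20}.
\]
Thus $p_k\leq\exp(-r_k^{1/10})$ for all $k\geq1$, and by monotonicity the same bound holds under $\P^a$. Choose $k\geq1$ with $r_k^2\leq n<r_k^{10}$. If $B(n)$ contains no $k$-bad vertex, a path as in the statement has at most $\delta_kn+r_k\leq3r^{-1/4}n$ marked vertices.
\end{proof}

Let $u'=(u+u_*)/2$. We apply Lemma~\ref{lem:sparse} with $a=u'$, some $a'\in(u_*,u')$, and the event that there is a vacant path from $0$ with $r$ vertices. This is allowed by \eqref{eq:sharp} if $r$ is a large constant. On any path, $r$ consecutive vertices the first of which is unmarked contain an occupied one. Hence there is $\kappa>0$ such that for all $n\geq1$
\begin{equation}\label{eq:kesten}
\P^{u'}\big(\text{some path $\gamma$ from $0$ with $n$ vertices has }T(\gamma)<\kappa n\big)\leq C\exp(-n^c),
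\end{equation}
and the same holds under $\P$ by monotonicity. This is the analogue of a classical estimate of Kesten for independent weights. Let $\rho(x)$ be the smallest integer $\rho\geq1$ such that every path $\gamma$ from $x$ with $|\gamma|\geq\rho$ has $T(\gamma)\geq\kappa|\gamma|$. It has a stretched exponential tail, so we can fix $C_1\geq2$ such that w.o.p.
\begin{equation}\label{eq:G1}
\rho(x)\leq\Lambda:=(\log N)^{C_1}\quad\text{for all }x\in B(N^2).
\end{equation}

We call a path $\gamma\subset B(N^2)$ \emph{regular} if
\begin{equation}\label{eq:regular}
|\gamma\cap B(x,s)|\leq C_2(s+\Lambda)\text{ for all }x\in\Z^3,\,s\geq1,\qquad g(\gamma,\gamma)\leq C_2(|\gamma|+Q)\log N.
\end{equation}
This is a deterministic property. Summing over dyadic $s$, it implies $\sup_xg(x,\gamma)\leq C\Lambda$.

\begin{Lem}\label{lem:regular}
If $C_2$ is large enough, then w.o.p.\ all geodesics contained in $B(N^2)$ are regular.
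\end{Lem}
\begin{proof}
Let $x,y$ be on a geodesic $\gamma$, with $|x-y|\leq s$ and $s\geq1$. The subpath between them has passage time at most $3s$, hence at most $\rho(x)+3s/\kappa$ vertices. So $|\gamma\cap B(x,s)|\leq2\rho(x)+Cs$ for all $x\in\gamma$. With \eqref{eq:G1}, this gives the first bound in \eqref{eq:regular}. It also gives $g(x,\gamma)\leq C(\rho(x)+\log N)$ for $x\in\gamma$.

It remains to show that $\sum_{x\in\gamma}\rho(x)\leq C(|\gamma|+Q)\log N$. If $|\gamma|\leq\sqrt Q$ this follows from \eqref{eq:G1}. Otherwise, mark $x$ if some path from $x$ with $n\in[\log N,\Lambda]$ vertices has passage time less than $\kappa n$. By \eqref{eq:kesten}, Lemma~\ref{lem:sparse} applies with $a=u$, $a'=u'$ and $r=\lceil\Lambda^4\rceil$. So w.o.p.\ every path $\gamma\subset B(N^2)$ with $|\gamma|\geq\sqrt Q$ has at most $3|\gamma|/\Lambda$ marked vertices. Under \eqref{eq:G1}, marked vertices have $\rho\leq\Lambda$ and unmarked ones have $\rho\leq1+\log N$.
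\end{proof}

\subsection{Concentration}

\begin{Lem}\label{lem:conc}
Uniformly in $A\subset\Z^3$ at distance $N$ from $0$, the variable $F=T(0,A)$ satisfies $\E[(F-\E F)^4]\leq C(N\log N)^2$, and $|F-\E F|\leq\sqrt N(\log N)^2$ w.o.p.
\end{Lem}
\begin{proof}
Let $\tilde F$ be the minimum of $3N$ and of $T(\gamma)$ over all regular paths $\gamma$ from $0$ to $A$ with at most $3N/\kappa$ vertices. Since $F\leq3N$, we have $\tilde F=F$ w.o.p.\ by \eqref{eq:G1} and Lemma~\ref{lem:regular}. For each $\omega$, either $D\tilde F=0$, or $0\leq D\tilde F\leq X_\gamma$ for a minimizing path $\gamma$. By \eqref{eq:momentsp} and \eqref{eq:regular}, for $|s|\leq c/\Lambda$,
\[
\int\big(e^{sD_w\tilde F}-1\big)^2\nu(dw)\leq s^2\int X_\gamma^2e^{2|s|X_\gamma}d\nu\leq Cs^2N\log N.
\]
By \eqref{eq:Wu}, $\Ent(e^{s\tilde F})\leq Cs^2N\log N\,\E[e^{s\tilde F}]$. Herbst's argument gives $\E[e^{s(\tilde F-\E\tilde F)}]\leq\exp(Cs^2N\log N)$ for $|s|\leq c/\Lambda$, and both claims follow.
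\end{proof}

The next lemma is a bound of the type proved by Alexander \cite{Ale}. We follow the argument of Tessera \cite{Tes}, which needs no independence.

\begin{Lem}\label{lem:shape}
W.o.p., for all $x,y\in B(N^2)$,
\begin{equation}\label{eq:shape}
|T(x,y)-\mu(y-x)|\leq(|x-y|+N^{1/4})^{1/2}(\log N)^3.
\end{equation}
\end{Lem}
\begin{proof}
Let $\bar T(x)=\E[T(0,x)]$ and $\phi(t)=\sqrt t(\log t)^2$. The function $\bar T$ is subadditive, so $\bar T\geq\mu$. The bound \eqref{eq:shape} is trivial if $|x-y|\leq N^{1/8}$. By Lemma~\ref{lem:conc}, it therefore suffices to show that $\bar T(x)\leq\mu(x)+C\phi(|x|)$ for large $x$.

Let $K_t=\{x\in\Z^3:\bar T(x)\leq t\}$ with $t$ large. By Lemma~\ref{lem:conc} and \eqref{eq:kesten}, there is a configuration in which the geodesics from $0$ to the points of $K_t$ stay in $B(Ct)$, and all passage times between points of $B(Ct)$ are within $C\phi(t)$ of their mean. Cut these geodesics into eight pieces of nearly equal passage time. This shows that each point of $K_t$ is a sum of eight points of $K_{t/8+C\phi(t)}$, so
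\[
\conv K_t\subset8\conv K_{t/8+C\phi(t)}.
\]
We iterate this $k$ times starting from $8^kt$. As $\sum_j\phi(8^jt)/(8^jt)\leq C\phi(t)/t$, we obtain $8^{-k}K_{8^kt}\subset\conv K_{t+C\phi(t)}$. Letting $k\to\infty$ yields $\{\mu\leq t\}\subset\conv K_{t+C\phi(t)}$.

Now let $x\in\Z^3$ and $t=\mu(x)/8$. By Carathéodory's theorem, $x=\sum_{i\leq4}a_iy_i$ with $y_i\in K_{t+C\phi(t)}$, $a_i\geq0$ and $\sum_ia_i=8$. Let $x'=\sum_i(a_i-\lfloor a_i\rfloor)y_i\in\Z^3$ and $j=\sum_i(a_i-\lfloor a_i\rfloor)\in\{0,1,2,3\}$. Then $\mu(x')\leq jt+C\phi(t)\leq\mu(x)/2$ and $\bar T(x)\leq(8-j)t+C\phi(t)+\bar T(x')$. Hence
\[
\bar T(x)-\mu(x)\leq\bar T(x')-\mu(x')+C\phi(t),
\]
and we conclude by iteration.
\end{proof}

We denote by $\G$ the event on which \eqref{eq:G1} and the conclusions of Lemmas~\ref{lem:regular} and \ref{lem:shape} hold.

\begin{Rk}\label{rk:negligible}
If $\dist(x,A)\leq2N^2$, then $D_wT(x,A)$ is at most $CN^2$, and it vanishes unless $w$ meets a given geodesic, which has at most $\rho(x)+CN^2$ vertices. So $\nu(DT(x,A)\neq0)$ and $\int(D_wT(x,A))^2\nu(dw)$ have second moments at most $N^C$. The contribution of $\G^c$ to their expectations is thus $O(N^{-k})$ for every $k$, even after summing over polynomially many pairs $(x,A)$.
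\end{Rk}

\section{The order of the variance}\label{sec:lower}

\subsection{Proof of Theorem~\ref{the:exponent}}

Let $\I^u_1$ be the set of vertices visited by exactly one trajectory of $\omega$.

\begin{Lem}\label{lem:single}
If $\dist(0,A)=N$, then $\E[\min_\gamma|\gamma\cap\I^u_1|]\geq cN$, where the minimum is over all geodesics from $0$ to $A$.
\end{Lem}
\begin{proof}
In this proof geodesics go from $0$ to $A$. Let $\Box(x,r)=x+[-r,r]^3$, and fix $r=\lceil48/\kappa\rceil$ and a large constant $K$. For $x$ such that $\Box(x,r)$ does not meet $A\cup\{0\}$, define two events.
\begin{itemize}
\item $E_x$: some geodesic has at least $13$ occupied vertices in $\Box(x,r)$, and the trajectories make at most $K$ visits in total to this cube.
\item $E'_x$: every geodesic meets $\I_1^u\cap\Box(x,r)$.
\end{itemize}
Since $\min_\gamma|\gamma\cap\I_1^u|\geq(2r+1)^{-3}\sum_x1_{E'_x}$, it suffices to prove that $\sum_x\P(E_x)\geq cN$ and $\P(E'_x)\geq c\,\P(E_x)$.

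Choose a geodesic as a function of $\omega$, and let $\gamma$ consist of its first $n=\lfloor N/2\rfloor$ vertices. W.o.p.\ at least $\kappa n$ of them are occupied. If $i_1<i_2<\dots$ are their positions along $\gamma$, at most $12n/r\leq\kappa n/4$ indices $j$ satisfy $i_{j+12}-i_j>r$. So for at least $\kappa n/2$ vertices $x\in\gamma$, the event $E_x$ is defined and its first condition holds. Next, mark $x$ if the total local time in $\Box(x,r)$ exceeds a constant $K'$. If $K'$ is large, Lemma~\ref{lem:sparse} with $a=u$, $a'=2u$ and a large constant radius shows that w.o.p.\ at most $\kappa n/10$ vertices of $\gamma$ are marked. If $K$ is then large, a vertex whose cube has more than $K$ visits is marked with probability at least $1/2$ given $\omega$. So the expected number of $x\in\gamma$ violating the second condition is at most $\kappa n/4$. This proves the first bound.

For the second bound, consider the excursions of the trajectories in $\Box(x,r)$, that is their maximal pieces contained in this cube. We condition on their endpoints and on the remaining parts of the trajectories. The excursions are then independent, and each takes any admissible value with $l$ steps with probability at least $6^{-l}/g(0,0)$. Suppose that $E_x$ has positive conditional probability, and let $\omega^\circ\in E_x$ be compatible with the conditioning. There are between $1$ and $K$ excursions. Let $\Sigma_j=\{y:|y-x|_\infty=j\}$. With conditional probability at least $c$, the first excursion has range $\Sigma_r\cup\Sigma_{r-1}$ and the others stay in $\Sigma_r$. Let $\omega'$ be such a configuration.

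In $\omega'$ the cube $\Box(x,r-2)$ is vacant, so any two points of $\Sigma_r$ are joined within $\Box(x,r)$ at cost at most $12$. Rerouting the geodesic given by $E_x$ shows that $T(0,A)$ is strictly smaller in $\omega'$ than in $\omega^\circ$. On the other hand, a path from $0$ which avoids $\Sigma_{r-1}$ costs at least as much in $\omega'$ as in $\omega^\circ$, because $\Sigma_r$ is fully occupied in $\omega'$. Hence all geodesics of $\omega'$ meet $\Sigma_{r-1}\subset\I^u_1$, and $\omega'\in E'_x$.
\end{proof}

Let $F=T(0,A)$, and let $\mathcal T$ be a finite set which w.o.p.\ contains a geodesic $\gamma$ from $0$ to $A$. Let $Y$ be the number of trajectories hitting $\mathcal T$, so that $\Var Y=u\capa(\mathcal T)$. Removing a trajectory $w$ decreases $F$ by at least $|\gamma\cap\I^u_1\cap w|$. By the Mecke formula and Lemma~\ref{lem:single},
\[
\Cov(F,Y)=\E\sum_{w\in\omega:\,w\cap\mathcal T\neq\varnothing}\big(F(\omega)-F(\omega-\delta_w)\big)\geq cN .
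\]
The Cauchy--Schwarz inequality now gives
\begin{equation}\label{eq:varcap}
\Var T(0,A)\geq cN^2/\capa(\mathcal T).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{the:exponent}]
The upper bound is contained in Lemma~\ref{lem:conc}. The lower bound is \eqref{eq:varcap} for $\mathcal T=B(3N/\kappa)$, whose capacity is at most $CN$.
\end{proof}

\subsection{Curved directions}

\begin{Lem}\label{lem:curved}
Almost every unit vector $\theta$ is curved.
\end{Lem}
\begin{proof}
The function $s(\theta)=\max\{x\cdot\theta:\mu(x)\leq1\}$ is convex, Lipschitz and homogeneous on $\R^3$. By Alexandrov's theorem, for almost every unit vector $\theta$ there is $C$ such that $s(\theta+\xi)\leq s(\theta)+p\cdot\xi+C|\xi|^2$ for all $\xi\in\R^3$, where $p=\nabla s(\theta)$. We have $\mu(p)=1$ and $p\cdot\theta=s(\theta)=1/\lambda$, and we take $v=\lambda p$. If $\mu(x)=1$, then $x\cdot(\theta+\xi)\leq s(\theta+\xi)$, and the choice $\xi=(x-p)/(2C)$ gives $\psi(x)\geq\lambda|x-p|^2/(4C)$. This implies \eqref{eq:curved} by homogeneity.
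\end{proof}

From now on $\theta$ is a fixed curved direction. The function $\psi$ is non-negative, positively homogeneous and subadditive. Let
\[
h_n(x)=T\big(x,\{y\in\Z^3:(y-x)\cdot\theta\geq n\}\big).
\]
Then $h_n(0)=H(n)$, $h_n(x)^z=h_n(x+z)$ for $x,z\in\Z^3$, and $|h_n(x)-h_n(x')|\leq C(1+|x-x'|)$.

Assume that $\G$ occurs, $N^{1/4}\leq n\leq N^{3/2}$ and $|x|\leq N^{3/2}$. A geodesic $\gamma$ for $h_n(x)$ has at most $Cn$ vertices by \eqref{eq:G1}. We apply \eqref{eq:shape} to the pair $(x,x+nv)$, and to the pieces obtained by cutting $\gamma$ at two vertices. This gives
\begin{equation}\label{eq:excess}
|h_n(x)-\lambda n|\leq C\sqrt n(\log N)^3,\qquad\psi(y'-y)\leq C\sqrt n(\log N)^3\ \text{ if $y$ precedes $y'$ on }\gamma .
\end{equation}
As in the work of Newman and Piza \cite{NP}, curvature then confines geodesics. By \eqref{eq:curved}, on $\G$,
\begin{equation}\label{eq:tube}
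\text{geodesics for $h_N(x)$ stay within distance $N^{4/5}$ of the segment $[x,x+Nv]$.}
\end{equation}
The same argument applies to geodesics from $x$ to $x+Nv$.

\begin{proof}[Proof of Theorem~\ref{the:clt}(i)]
The upper bounds follow from Theorem~\ref{the:exponent}. Let $\mathcal T$ be the set of vertices within distance $N^{4/5}$ of $[0,Nv]$, and $e_{\mathcal T}$ its equilibrium measure. By \eqref{eq:green}, $\sum_{0\leq j\leq N}g([jv],y)\geq c\log N$ for all $y\in\mathcal T$. Since $\sum_yg(x,y)e_{\mathcal T}(y)\leq1$ for all $x$, we get $\capa(\mathcal T)\leq CN/\log N$. We conclude by \eqref{eq:varcap} and \eqref{eq:tube}.
\end{proof}

\section{Gaussian fluctuations}\label{sec:clt}

The transversal displacements allowed by \eqref{eq:excess} are described by
\[
\Omega=\{z\in\theta^\perp:\psi(Nv+z)\leq Q\sqrt N\},\qquad W=\max_{z\in\Omega}|z| .
\]
The set $\Omega$ is compact and convex. It contains the disc of radius $\sqrt N$ around $0$ in $\theta^\perp$, since $\psi$ is Lipschitz. Together with \eqref{eq:curved}, this gives $\sqrt N\leq W\leq N^{4/5}$. The following result is the heart of the argument, and is proved in Section~\ref{sec:translation}.

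\begin{Prop}\label{pro:translation}
Let $S\subset\{x\in B(N):|x\cdot\theta|\leq\sqrt N\}$ satisfy $1\leq|S|\leq Q^7$, and let $F$ be either $\max_Sh_N$ or $\min_Sh_N$. Then for all $z\in\Z^3$ with $|z|\leq Q^2W$,
\[
\E|F^z-F|\leq C\sqrt N(\log N)^{3/8}.
\]
\end{Prop}

We first deduce that passage times to planes are almost additive. Let $x_j=[jNv]$.

\begin{Lem}\label{lem:additive}
For each integer $k\geq1$ there is $C(k)<\infty$ such that for $N$ large enough
\[
\E\Big|H(kN)-\sum_{j=0}^{k-1}h_N(x_j)\Big|\leq C(k)\sqrt N(\log N)^{2/5}.
\]
\end{Lem}
\begin{proof}
\emph{A net.} By John's theorem, there are $z_0\in\Omega$ and a parallelogram $\Pi=\{sa+s'b:|s|,|s'|\leq1\}\subset\theta^\perp$ with $z_0+\Pi\subset\Omega\subset z_0+3\Pi$. In particular $|a|,|b|\leq W$ and, as $0\in\Omega$, $\Omega\subset6\Pi$. Let $\delta=Q^{-2}$, let $M\in[Q^3,2Q^3)$ be a power of two, and put
\[
S_0=\{i\delta a+j\delta b:-M\leq i,j<M\},\qquad S=\{i[\delta a]+j[\delta b]:-M\leq i,j<M\},
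\]
where $i,j$ are integers. Corresponding points of $S_0$ and $S$ are at distance at most $CQ^3$.

The set $S$ is obtained from a single point by $2\log_2(2M)\leq C(\log N)^{1/40}$ operations $S'\mapsto S'\cup(S'+z)$ with $|z|\leq Q^2W$. By Proposition~\ref{pro:translation}, each operation changes $\E[\max_{S'}h_N]$ and $\E[\min_{S'}h_N]$ by at most $C\sqrt N(\log N)^{3/8}$. Since $\frac38+\frac1{40}=\frac25$,
\[
\E\big[\max_Sh_N-\min_Sh_N\big]\leq C\sqrt N(\log N)^{2/5}.
\]
As $0\in S$, by translation invariance it is now enough to prove that on $\G$
\begin{equation}\label{eq:sandwich}
\sum_{j<k}\min_{jNv+S_0}h_N-4k\sqrt N\leq H(kN)\leq\sum_{j<k}\max_{jNv+S_0}h_N+4k\sqrt N .
\end{equation}
We use three observations, in which $y^\perp=y-(y\cdot\theta)v$.
\begin{enumerate}
\item[(a)] If $l\geq1$, $y\cdot\theta\leq lN$ and $\psi(y)\leq Q\sqrt N$, then $y^\perp\in l\Omega$. Indeed $\psi(lNv+y^\perp)\leq\psi(y)$ by subadditivity.
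\item[(b)] For each $z\in10k\Pi$, both $z+\delta\Omega$ and $z-\delta\Omega$ meet $S_0$. Indeed they contain a translate of $\delta\Pi$, and $\delta M\geq Q$.
\item[(c)] On $\G$, let $|y|\leq N^{3/2}$. If $y'-y$ is within bounded distance of $\delta(Nv+\Omega)$, then $T(y,y')\leq\lambda\delta N+\sqrt N$ by \eqref{eq:shape}. If $(y'-y)\cdot\theta\geq\delta N-1$, then $T(y,y')\geq\lambda\delta N-\sqrt N$ by \eqref{eq:excess}.
\end{enumerate}

\emph{Lower bound.} On a geodesic for $H(kN)$, let $y_j$ and $y_j'$ be the first vertices with $y\cdot\theta\geq jN$ and $y\cdot\theta\geq(j+\delta)N$ respectively. For $j<k$, by \eqref{eq:excess}, (a) and (b) there is $s\in S_0$ with $(y'_j)^\perp-s\in\delta\Omega$. By (c), $T(jNv+s,y'_j)\leq T(y_j,y'_j)+2\sqrt N$. Continuing along the geodesic from $y_j'$, we get $h_N(jNv+s)\leq T(y_j,y_{j+1})+3\sqrt N$. We sum this over $j<k$.

\emph{Upper bound.} We construct points $\xi_j=jNv+s_j$ with $s_j\in S_0\cap7j\Pi$, starting from $s_0=0$. Follow a geodesic for $h_N(\xi_j)$ up to its first vertex $y$ with $(y-[\xi_j])\cdot\theta\geq(1-\delta)N$. By \eqref{eq:excess} and (a), $z=(y-[\xi_j])^\perp\in\Omega$. By (b) we can choose $s_{j+1}\in S_0\cap(s_j+z+\delta\Omega)$. By (c), going from $y$ to $\xi_{j+1}$ costs at most $2\sqrt N$ more than the rest of the geodesic. Hence $T(\xi_j,\xi_{j+1})\leq h_N(\xi_j)+3\sqrt N$. We sum this over $j<k$ and use $\xi_k\cdot\theta=kN$.
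\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:clt}(ii) and (iii)]
Lemma~\ref{lem:additive} with $k=2$ gives
\[
\Big|\frac{\E[H(2N)]}{2N}-\frac{\E[H(N)]}{N}\Big|\leq CN^{-1/2}(\log N)^{2/5}.
\]
By \eqref{eq:excess}, $\E[H(N)]/N\to\lambda$. Summing along the sequence $2^jN$ proves (ii).

Fix $k$ and $0\leq i<j<k$. We claim that
\begin{equation}\label{eq:cov}
0\leq\Cov\big(h_N(x_i),h_N(x_j)\big)\leq C(k)N.
\end{equation}
By \eqref{eq:OU}, \eqref{eq:moments12} and Remark~\ref{rk:negligible}, it suffices to show that $g(\gamma,\gamma')\leq C(k)N$ when $\gamma,\gamma'$ are geodesics for $h_N(x_i)$ and $h_N(x_j)$ in two configurations belonging to $\G$. By \eqref{eq:tube}, the vertices of $\gamma$ within distance $s$ of $\gamma'$ lie in $B(x_{i+1},C(s+N^{4/5}))$. By \eqref{eq:regular}, there are thus at most $C(s+N^{4/5})(s+\Lambda)$ pairs in $\gamma\times\gamma'$ at distance at most $s$. Dividing by $s$ and summing over dyadic $s\leq C(k)N$ gives \eqref{eq:cov}.

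Let $\sigma_N^2=\Var H(N)$, $Z_N^j=(h_N(x_j)-\E[H(N)])/\sigma_N$ and $Z_N=Z_N^0$. By (i) and Lemma~\ref{lem:conc}, $\E[Z_N^4]\leq C$. After centering, the difference in Lemma~\ref{lem:additive} is $o(\sigma_N)$ in $L^1$ and $O(\sigma_N)$ in $L^4$, hence $o(\sigma_N)$ in $L^2$. With \eqref{eq:cov}, this shows that $\sigma^2_{kN}/\sigma_N^2\to k$ and
\[
Z_{kN}-k^{-1/2}\sum_{j<k}Z_N^j\longrightarrow0\quad\text{in $L^2$ as }N\to\infty .
\]
The variables $Z_N^j$ are increasing in $\omega$, hence associated by the Harris--FKG inequality. Newman's inequality \cite{New} and \eqref{eq:cov} therefore give, for $\tau\in\R$,
\[
\Big|\E\Big[\prod_{j<k}e^{\mathrm i\tau Z_N^j/\sqrt k}\Big]-\E\big[e^{\mathrm i\tau Z_N/\sqrt k}\big]^k\Big|\leq\frac{\tau^2}k\sum_{i<j}\Cov(Z_N^i,Z_N^j)\longrightarrow0 .
\]
Uniformly in $N$, we have $\E[e^{\mathrm i\tau Z_N/\sqrt k}]=1-\tau^2/(2k)+O(|\tau|^3k^{-3/2})$. Since $N$ is a real parameter, we obtain $\limsup_N|\E[e^{\mathrm i\tau Z_N}]-e^{-\tau^2/2}|\leq C(\tau)k^{-1/2}$ for every $k$. So $Z_N$ is asymptotically standard Gaussian, and (iii) follows from (i) and (ii).
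\end{proof}

\section{Proof of Proposition~\ref{pro:translation}}\label{sec:translation}

We replace $F$ by a functional $G$ which is averaged over small translations and depends smoothly on the passage times. We then apply Lemma~\ref{lem:spectral} to $P_tG$. The parameters are
\[
\eps=Q^{-20},\quad\beta=Q^{-4},\quad m=\lfloor Q^{-5}\sqrt N\rfloor,\quad L=N/m,\quad t=(\log N)^{-1/4},\quad r=We^{-\sqrt{\log N}}.
\]
Note that $L\leq2Q^5\sqrt N$ and $r\geq N^{0.49}$. Let $\mathbf e$ be a unit vector with $W\mathbf e\in\Omega$, and let $\zeta(y)=y^\perp\cdot\mathbf e$. This linear form satisfies $\zeta(v)=0$, $\zeta(\mathbf e)=1$ and $|\zeta(y)|\leq C|y|$.

\subsection{Averaging and smoothing}

For integers $1\leq s\leq\eps W$ let $z_s=[s\mathbf e]$. We first show, by an argument in the style of Dekking and Host \cite{DH}, that
\begin{equation}\label{eq:smallshift}
\E|F^{z_s}-F|\leq\sqrt N .
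\end{equation}
Let $x=[-\eps Nv]$ and $\eta=Q^{-9}\sqrt N$. Since $s\mathbf e\in\eps\Omega$, we have $\psi(\eps Nv+s\mathbf e)\leq\eps Q\sqrt N$. On $\G$,
\[
h_N(x)+\lambda\eps N-\eta\leq h_{(1+\eps)N}(x)\leq\lambda\eps N+\eta+\min\{h_N(0),h_N(z_s)\}.
\]
For the first inequality, cut a geodesic when it enters $\{y:(y-x)\cdot\theta\geq N\}$ and apply \eqref{eq:excess} to the last part. For the second, go first from $x$ to $0$ or to $z_s$ and use \eqref{eq:shape}. The variables $h_N(x)$, $h_N(0)$ and $h_N(z_s)$ have the same mean, and $|a-b|=a+b-2\min\{a,b\}$. Hence $\E|h_N(z_s)-h_N(0)|\leq5\eta$. Summing over the at most $Q^7$ points of $S$ gives \eqref{eq:smallshift}.

A \emph{skeleton} from $x$ is a sequence of vertices $\pi=(y_0=x,y_1,\dots,y_m)$ such that
\[
(y_i-x)\cdot\theta\in[iL,iL+1)\quad\text{and}\quad|y_i-y_{i-1}|\leq C_3L\quad\text{for all }1\leq i\leq m,
\]
and such that all but at most $N^{0.49}$ indices $i$ are \emph{straight}, meaning that $\psi(y_i-y_{i-1})\leq N^{0.28}$. Let $T_\pi=\sum_iT(y_{i-1},y_i)$, which is at least $h_N(x)$. We only consider starting points $x\in\bigcup_s(S+z_s)$, so that
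\begin{equation}\label{eq:planes}
|y_i\cdot\theta-iL|\leq L\quad\text{for all skeletons and all }i.
\end{equation}

On $\G$, the first vertices of a geodesic for $h_N(x)$ in the half-spaces $\{y:(y-x)\cdot\theta\geq iL\}$ form a skeleton, if $C_3$ is large enough. Indeed \eqref{eq:excess} gives $\psi(y_i-y_{i-1})\leq L$, which bounds the increments. Then \eqref{eq:shape} and \eqref{eq:excess} give $\sum_i\psi(y_i-y_{i-1})\leq Cm\sqrt L(\log N)^3\leq N^{0.76}$, which bounds the number of indices that are not straight. So $\min_\pi T_\pi\leq h_N(x)+m$ on $\G$. Define
\[
\tilde h(x)=-\frac1\beta\log\sum_{\pi\text{ from }x}e^{-\beta T_\pi},\qquad\tilde F=\pm\frac1\beta\log\sum_{x\in S}e^{\pm\beta\tilde h(x)},\qquad G=\frac1{\lfloor\eps W\rfloor}\sum_s\tilde F^{z_s},
\]
with the sign $+$ if $F$ is a maximum and $-$ if it is a minimum. There are at most $N^{2m}$ skeletons from $x$, so $|\tilde h(x)-h_N(x)|\leq m+2m\beta^{-1}\log N\leq\sqrt N$ on $\G$. All these functionals are bounded by $CN$. With \eqref{eq:smallshift} we get $\E|G-F|\leq C\sqrt N$. It therefore suffices to prove that
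\begin{equation}\label{eq:goal}
\|G^z-G\|^2\leq CN(\log N)^{3/4}.
\end{equation}

The functional $G$ comes with a law $p=p(\omega)$ on skeletons. To sample from it, choose $s$ uniformly, then $x\in S+z_s$ with probability $q_s(x)$ proportional to $e^{\pm\beta\tilde h(x)}$, and then a skeleton $\pi$ from $x$ with probability $p_x(\pi)$ proportional to $e^{-\beta T_\pi}$.

\subsection{The effect of one trajectory}

Assume that $\G$ occurs. For a skeleton $\pi$, let $\gamma_i$ be a geodesic from $y_{i-1}$ to $y_i$. Let $\Phi_i(A)$ be the increase of $T(y_{i-1},y_i)$ when a set $A$ is added to $\I^u$. Identifying a trajectory with its range, we put $\Phi_\pi(w)=\sum_i\Phi_i(w)=D_wT_\pi$. The following properties hold for a constant $C_4$.
\begin{enumerate}
\item[(P1)] The path $\gamma_i$ is regular, is contained in $B(y_i,C_4L)$, and has at most $C_4L$ vertices.
\item[(P2)] $\Phi_i(A)$ is a non-decreasing function of $A\cap B(y_i,C_4L)$, and $0\leq\Phi_i(A)\leq|A\cap\gamma_i|$.
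\item[(P3)] If $i$ is straight, then $|\zeta(y)-\zeta(y_i)|\leq N^{0.4}$ for all $y\in\gamma_i$.
\end{enumerate}
Indeed $T(y_{i-1},y_i)\leq3C_3L$ in every configuration. By \eqref{eq:G1}, a path from $y_i$ with more than $C_4L$ vertices costs more than this, even before adding $A$. This gives (P1) and (P2). If $i$ is straight, \eqref{eq:shape} gives $\psi(y_i-y)\leq2N^{0.28}$ for $y\in\gamma_i$, and (P3) follows from \eqref{eq:curved}.

By (P1) and \eqref{eq:planes}, $g(\gamma_i,\gamma_j)\leq CL/|i-j|$ when $|i-j|\geq C$. By \eqref{eq:regular} and positive definiteness, $g(\gamma_i,\gamma_j)\leq CL\log N$ for all $i,j$. Similarly $\sup_x\sum_ig(x,\gamma_i)\leq C\Lambda$. By (P2) and \eqref{eq:momentsp}, uniformly in $\pi$,
\begin{equation}\label{eq:Phimoments}
\int\Phi_\pi^k\,d\nu\leq C\,k!\,(C\Lambda)^{k-2}N\log N\quad\text{for all integers }k\geq2 .
\end{equation}

Let $Y_x=\sum_\pi p_x(\pi)\Phi_\pi$ and $V_x=\sum_\pi p_x(\pi)\Phi_\pi^2\geq Y_x^2$. We have $D\tilde h(x)=-\beta^{-1}\log\sum_\pi p_x(\pi)e^{-\beta\Phi_\pi}\geq0$. Jensen's inequality and the bounds $-\log a\geq1-a$ and $1-e^{-a}\geq a-a^2$ give
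\begin{equation}\label{eq:Dh}
Y_x-\beta V_x\leq D\tilde h(x)\leq Y_x .
\end{equation}
The Hessian of the map $(a_x)\mapsto\pm\beta^{-1}\log\sum_xe^{\pm\beta a_x}$ is $\pm\beta$ times the variance form of a probability vector. By Taylor's formula and \eqref{eq:Dh},
\[
\Big|D\tilde F^{z_s}-\sum_xq_s(x)Y_x\Big|\leq2\beta\max_{x\in S+z_s}V_x .
\]
By \eqref{eq:Phimoments} with $k=4$, the square of the right-hand side has $\nu$-integral at most $C\beta^2Q^7\Lambda^2N\log N\leq N$. We average over $s$, and use Remark~\ref{rk:negligible} on $\G^c$. This shows that
\begin{equation}\label{eq:Gamma}
\Gamma:=1_\G\sum_\pi p(\pi)\Phi_\pi\quad\text{satisfies}\quad\|DG-\Gamma\|\leq2\sqrt N\quad\text{and}\quad\|\Gamma\|^2\leq CN\log N .
\end{equation}

\subsection{Separation of two resampled skeletons}

Given $\omega$, let $\omega'$ and $\omega''$ be two independent copies of $\omega_t$. Given all three, sample $\pi'=(y'_i)$ and $\pi''=(y''_j)$ independently from $p(\omega')$ and $p(\omega'')$.

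\begin{Lem}\label{lem:chaos}
For all $1\leq i,j\leq m$, one has $\P(|\zeta(y'_i)-\zeta(y''_j)|\leq r)\leq C/Q$.
\end{Lem}
\begin{proof}
Partition $\R$ into intervals $J$ of length $r$, and let $f_{i,J}(\omega)$ be the $p(\omega)$-probability that $\zeta(y_i)\in J$. For each $i$ we have $\sum_Jf_{i,J}=1$, and at most $N$ of these functionals are not identically zero.

We check the assumption of Lemma~\ref{lem:hyper}. By \eqref{eq:Dh}, adding $w$ multiplies each $p_x(\pi)$ and each $q_s(x)$ by at most $\exp(\beta\max_xY_x(w))$. So $f_{i,J}(\omega+\delta_w)\leq2f_{i,J}(\omega)$, unless $Y_x(w)>1/(4\beta)$ for one of the at most $N$ starting points $x$. On $\G$, Jensen's and Markov's inequalities and \eqref{eq:Phimoments} with $k=\lceil Q\rceil$ show that this exceptional set of $w$ has $\nu$-measure at most $e^{-Q}$. On $\G^c$ we use Remark~\ref{rk:negligible}. Hence Lemma~\ref{lem:hyper} applies with $\eta=1/N$.

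By translation invariance, the law of $\zeta(y_i)-\zeta(z_s)$, averaged over $\omega$, is the same for each value of $s$. Since $s$ is uniform and $|\zeta(z_s)-s|\leq C$,
\[
\E[f_{i,J}]+\frac1N\leq\alpha:=\frac{Cr}{\eps W}=CQ^{20}e^{-\sqrt{\log N}} .
\]
Lemma~\ref{lem:hyper} now gives
\[
\sum_J\E[(P_tf_{i,J})^2]\leq C\alpha^{t/6}\leq C\exp\big(-c(\log N)^{1/4}\big)\leq1/Q.
\]
The probability in the statement is at most the sum of $\E[P_tf_{i,J}\,P_tf_{j,J'}]$ over equal or adjacent intervals $J,J'$. We conclude by the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Distant pieces and conclusion}

\begin{Lem}\label{lem:far}
Let $l\geq1$, $B=B(y,l)$ and $B'=B(y',l)$, with $R=|y-y'|\geq10l$. Let $\Phi(A)$ be a non-decreasing function of $A\cap B$ such that $0\leq\Phi(A)\leq|A\cap\gamma|$ for some $\gamma\subset B$ with $|\gamma|\leq l$. Let $\Phi',\gamma'$ satisfy the same conditions in $B'$. Then
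\[
\Big|\langle\Phi,\Phi'\rangle-\frac2u\,g(y,y')\int\Phi\,d\nu\int\Phi'\,d\nu\Big|\leq\frac{Cl^3}{R^2}.
\]
\end{Lem}
\begin{proof}
We reveal $\Phi$ forwards and $\Phi'$ backwards in time, by setting
\[
a_k=\Phi(w(-\infty,k])-\Phi(w(-\infty,k-1]),\qquad a'_k=\Phi'(w[k,\infty))-\Phi'(w[k+1,\infty)).
\]
These increments are non-negative, their sums are $\Phi(w)$ and $\Phi'(w)$, and they vanish unless $w_k\in B$, respectively $w_k\in B'$. Let $I(w)=\sum_{k<k'}a_ka'_{k'}$. Since $a_k$ depends only on the past and $a'_{k'}$ only on the future, \eqref{eq:rooted} and the Markov property give
\[
\int I\,d\nu=u\sum_{x\in B,\,x'\in B'}E_x[a_0]\,g(x,x')\,E_{x'}[a'_0].
\]
By \eqref{eq:rooted} again, $u\sum_xE_x[a_0]=\int\Phi\,d\nu\leq ul$, and similarly for $\Phi'$. By \eqref{eq:green}, $\int I\,d\nu$ is thus within $Cl^3/R^2$ of $u^{-1}g(y,y')\int\Phi\,d\nu\int\Phi'd\nu$. The same holds for the function $I'$ obtained by exchanging the roles of $\Phi$ and $\Phi'$.

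We always have $0\leq I,I'\leq\Phi\Phi'$. If all visits of $w$ to one ball precede all its visits to the other, then $I+I'=\Phi\Phi'$. Call $w$ alternating otherwise. Then $|\Phi\Phi'-I-I'|\leq X_\gamma X_{\gamma'}1\{w\text{ is alternating}\}$.

Suppose that an alternating $w$ is at $x\in\gamma$ at time $0$ and at $x'\in\gamma'$ at a time $k>0$. Then it visits $B'$ before time $0$, or it visits $B$ after time $k$, or it visits $B'$ and then $B$ between times $0$ and $k$. By the strong Markov property, the $E_x$-probability of each case, summed over $k$, is at most $C(l/R)(1/R)$. We sum over $x$ and $x'$, treat the opposite order of visits in the same way, and use \eqref{eq:rooted}. This gives $\int|\Phi\Phi'-I-I'|\,d\nu\leq Cl^3/R^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:translation}]
Denote by $\gamma'_i,\Phi'_i$ and $\gamma''_j,\Phi''_j$ the objects associated with $(\omega',\pi')$ and $(\omega'',\pi'')$. Since $U_z$ is unitary,
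\begin{equation}\label{eq:replica}
\|(1-U_z)P_t\Gamma\|^2=2\,\E\Big[1\{\omega',\omega''\in\G\}\sum_{i,j}\big\langle\Phi'_i,(1-U_z)\Phi''_j\big\rangle\Big].
\end{equation}
Let $K=\lceil C_5(1+|z|/L)\rceil$ for a large constant $C_5$, so that $KL\leq CQ^5W$.

\emph{Terms with $|i-j|>K$.} By \eqref{eq:planes}, both $y''_j$ and $y''_j+z$ are at distance at least $|i-j|L/2$ from $y'_i$. By (P1) and (P2), Lemma~\ref{lem:far} applies with $l=C_4L$ to the pairs $(\Phi'_i,\Phi''_j)$ and $(\Phi'_i,U_z\Phi''_j)$. The functions $\Phi''_j$ and $U_z\Phi''_j$ have the same $\nu$-integral, and all the integrals are at most $CL$. Using \eqref{eq:green} to compare $g(y_i',y_j'')$ with $g(y_i',y_j''+z)$, we get
\[
\big|\big\langle\Phi'_i,(1-U_z)\Phi''_j\big\rangle\big|\leq C(L+|z|)/|i-j|^2 .
\]
These terms sum to at most $Cm(L+|z|)/K\leq CN$.

\emph{Terms with $|i-j|\leq K$.} As $U_z\Phi''_j\geq0$, each term is at most $\langle\Phi'_i,\Phi''_j\rangle\leq2u\,g(\gamma'_i,\gamma''_j)$. We split the pairs $(x,y)\in\gamma'_i\times\gamma''_j$ according to whether $|x-y|$ exceeds $c_1r$, for a small constant $c_1$.

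Fix $i$ and $x\in\gamma'_i$. By (P1), \eqref{eq:regular} and \eqref{eq:planes}, for $s\geq c_1r$ the paths $\gamma''_j$ with $|i-j|\leq K$ have in total at most $C\min\{s,KL\}$ vertices in $B(x,s)$, counted with multiplicity. We sum over dyadic $s$, and then over the at most $CN$ choices of $i$ and $x$. The pairs with $|x-y|>c_1r$ thus contribute at most
\[
CN\log(2+KL/r)\leq CN\sqrt{\log N}.
\]

By (P3), if $c_1$ is small enough, a pair with $|x-y|\leq c_1r$ can only exist if $i$ is not straight for $\pi'$, or $j$ is not straight for $\pi''$, or $|\zeta(y'_i)-\zeta(y''_j)|\leq r$. For such $i,j$ we use the bound $g(\gamma'_i,\gamma''_j)\leq CL\Lambda/(1+|i-j|)$, which follows from (P1) and \eqref{eq:planes}. The first two cases contribute at most $CN^{0.49}L\Lambda\log N\leq N$. By Lemma~\ref{lem:chaos}, the third contributes at most $CQ^{-1}N\Lambda\log N\leq N$ in expectation.

Altogether, \eqref{eq:replica} is at most $CN\sqrt{\log N}$. By \eqref{eq:OU} and \eqref{eq:Gamma}, we deduce that
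\[
\|(1-U_z)DP_tG\|\leq C\sqrt N(\log N)^{1/4}\quad\text{and}\quad\|DP_tG\|\leq\|DG\|\leq C\sqrt N(\log N)^{1/2}.
\]
Lemma~\ref{lem:spectral} gives $\|(P_tG)^z-P_tG\|^2\leq CN(\log N)^{3/4}$. Finally, by \eqref{eq:OU} and the choice of $t$, we have $\|G-P_tG\|^2\leq t\|DG\|^2\leq CN(\log N)^{3/4}$. These two bounds and translation invariance imply \eqref{eq:goal}.
\end{proof}

\end{document}
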